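\documentclass[a4paper,11pt,oneside,reqno]{amsart}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsthm,mathtools}
\usepackage[margin=2.7cm]{geometry}
\usepackage[colorlinks,linkcolor=blue,citecolor=blue]{hyperref}

\newcommand{\E}{\mathbb{E}}
\renewcommand{\P}{\mathbb{P}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\dd}{\,\mathrm{d}}
\newcommand{\eps}{\varepsilon}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\DeclareMathOperator{\Lip}{Lip}
\DeclareMathOperator{\osc}{osc}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{definition}[theorem]{Definition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
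\numberwithin{equation}{section}

\title[Unique ergodicity for 2D Euler and gSQG with rough Kraichnan noise]{Unique ergodicity for 2D Euler and gSQG with rough\\ Kraichnan noise, without viscosity or friction}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study the 2D Euler equations on the torus with a steady deterministic force and a transport noise of Kraichnan type, with neither viscosity nor friction. The noise has spatial regularity $\alpha\in(0,2/3]$. It may be arbitrarily weak and confined to arbitrarily small scales, while the force may be arbitrarily large. We prove that there is exactly one stationary state and that it attracts every solution at a stretched exponential rate. The same holds for the Navier--Stokes equations, with constants independent of the viscosity. As a consequence, the inviscid limit holds uniformly in time, the stationary enstrophy dissipation has a strictly positive limit, and the spectrum obeys an exact power law with an explicit constant. Analogous results hold for the SQG and generalized SQG equations.
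\end{abstract}

\maketitle

\section{Introduction}

This paper concerns the long-time behaviour of forced two-dimensional active scalars stirred by a rough transport noise. On $\T^2=(\R/2\pi\Z)^2$ we consider
\begin{equation}\label{eq:spde}
\begin{cases}
\dd\theta+u\cdot\nabla\theta\dd t+\circ\dd W\cdot\nabla\theta=(\nu\Delta\theta+f)\dd t,\\
u=\cK\theta:=-\nabla^\perp\Lambda^{\beta-2}\theta,\qquad \theta|_{t=0}=\theta_0 .
\end{cases}
\end{equation}
Here $\Lambda=(-\Delta)^{1/2}$, $\nu\in[0,1]$, the force $f$ is deterministic and time-independent, and $\theta_0$, $f$ have zero mean. For $\beta=0$ this is the vorticity form of the Euler equations (Navier--Stokes if $\nu>0$). For $\beta=1$ it is SQG, and $\beta\in(0,1)$ gives the generalized SQG (gSQG) family. The Gaussian field $W$ is divergence free and Brownian in time, with
\[
\E[W_t(x)\otimes W_{t'}(y)]=(t\wedge t')\sum_{k\in\Z^2\setminus\{0\}}q(k)P_k^\perp e^{ik\cdot(x-y)},\qquad P^\perp_k=I-\frac{k\otimes k}{|k|^2}.
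\]
We assume that $q\ge0$ depends only on $|k|$ and has a Kraichnan tail \cite{Kra}: for some $\alpha\in(0,1)$ and $\sigma>0$,
\begin{equation}\label{eq:tail}
\lim_{|k|\to\infty}|k|^{2+2\alpha}q(k)=\sigma^2 .
\end{equation}
Since $W$ is meant to model unresolved scales, the main example is
\begin{equation}\label{eq:cutoff}
q(k)=\sigma^2|k|^{-2-2\alpha}\,\mathbf 1_{|k|\ge k_0}.
\end{equation}

Statistical theories of turbulence take for granted that a steadily forced fluid settles into a stationary state, which forgets the initial condition and has a limit as $\nu\to0$. At fixed $\nu>0$ and with additive noise, the first two properties are theorems \cite{HM06,HM08,KS}, but the estimates degenerate with $\nu$. Accordingly, the flux laws of \cite{BCPW} are conditional. At $\nu=0$, unique stationary states are known for the Burgers equation \cite{EKMS} and for a dyadic model \cite{ABCFP}. For the Euler equations one usually adds a linear friction. Invariant measures then exist \cite{BF}, and uniqueness has been obtained for strong friction \cite{BFZ,KTW}. However, in the deterministic setting friction is known to suppress the anomalous dissipation of enstrophy \cite{CR}.

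Rough transport noise offers another way to remove what the force injects. It formally conserves every $L^p$ norm, yet it dissipates and regularizes passive scalars \cite{Row24,GGM,DGP,Row25}. Coghi and Maurelli \cite{CM} discovered that it restores uniqueness for 2D Euler with unbounded vorticity. This was extended to gSQG in \cite{BGM}, and to all $\alpha\in(0,1)$ by Bagnara and Galeati \cite{BG}, who single out $\alpha=2/3$ as the value matching Richardson--Kolmogorov scaling. The question motivating \cite{BG} is whether nonlinear fluid models share the anomalous behaviour of passive scalars, and whether it stabilizes them. Answers on finite time intervals were given in \cite{GLP,LT}.

We answer this question for infinite times. We show that \eqref{eq:spde} has a unique, attracting stationary state at $\nu=0$, that this state is the limit of the viscous ones, and that it carries a cascade with an exact spectrum. To our knowledge, this is the first unique ergodicity theorem for the forced Euler equations with neither viscosity nor friction.

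\subsection{Main results and comments}

For $p$ large, \eqref{eq:spde} defines a Markov semigroup $P^\nu_t$ on the space $L^p$ of mean-zero functions, for every $\nu\in[0,1]$ (Theorem \ref{thm:wp}). Let $\cW$ be the Wasserstein distance associated with the metric $1\wedge\|\theta-\theta'\|_{H^{-2}}$, which induces the weak topology on bounded subsets of $L^p$.

\begin{definition}
We say that \eqref{eq:spde} is \emph{uniformly mixing in $L^p$} if there are $a,C>0$ with the following property. For every $\nu\in[0,1]$, the semigroup $P^\nu_t$ has exactly one invariant probability measure $\mu^\nu$ on $L^p$, and
\[
\mu^\nu(\|\theta\|_{p}>R)\le Ce^{-R^a},\qquad \cW\big(P^\nu_t(\theta_0,\cdot),\mu^\nu\big)\le Ce^{-t^a}
\]
for all $R>0$, $\theta_0\in L^p$ and $t\ge\|\theta_0\|_p^2$.
\end{definition}

\begin{theorem}[2D Euler]\label{thm:euler}
Let $\beta=0$ and $\alpha\in(0,2/3]$. There are $k_*$ and $p_*$, depending only on $\alpha$, such that the following holds. Let $q$ be given by \eqref{eq:cutoff}, with any $\sigma>0$ and any $k_0\ge k_*$, and let $f\in H^1$. Then \eqref{eq:spde} is uniformly mixing in $L^p$ for every $p\in[p_*,\infty)$.
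\end{theorem}

For rougher noise, the tail condition \eqref{eq:tail} alone suffices for Euler, and other values of $\beta$ are allowed.

\begin{theorem}[gSQG]\label{thm:gsqg}
Let $\beta\in[0,1]$ and $4\alpha+\beta<2$. Let $q$ satisfy \eqref{eq:tail}; if $\alpha+\beta\ge1$, assume also that $q(k)>0$ for all $k\neq0$. Then, for every $f\in H^1$, \eqref{eq:spde} is uniformly mixing in $L^p$ for all finite $p\ge p_*(\alpha,\beta)$.
\end{theorem}

The third result describes the stationary state. Lebesgue measure on $\T^2$ is normalized to have mass one.

\begin{theorem}[Inviscid limit, zeroth law and spectrum]\label{thm:turb}
Under the assumptions of Theorem \ref{thm:euler} or Theorem \ref{thm:gsqg}, let $f\ne0$.
\begin{enumerate}
\item[i)] For every $R$ there is $C$ such that, for $\|\theta_0\|_p\le R$ and $\nu\in(0,1/3]$,
\[
\sup_{t\ge0}\cW\big(P_t^\nu(\theta_0,\cdot),P^0_t(\theta_0,\cdot)\big)+\cW(\mu^\nu,\mu^0)\le C\sqrt\nu\,|\log\nu|^C .
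\]
\item[ii)] The dissipation rate has a positive limit:
\[
\lim_{\nu\downarrow0}\ \nu\int\|\nabla\theta\|_2^2\dd\mu^\nu=\epsilon:=\int\la f,\theta\ra\dd\mu^0>0 .
\]
\item[iii)] As $N\to\infty$ and $\nu N^{2\alpha}\to0$, the value $\nu=0$ being allowed,
\[
N^{2-2\alpha}\sum_{|n|>N}\int|\hat\theta(n)|^2\dd\mu^\nu\longrightarrow\frac{4\alpha^2(1+\alpha)}{\pi}\,\frac{\epsilon}{\sigma^2}.
\]
\end{enumerate}
\end{theorem}

\begin{remark}[The role of the noise]
There is no smallness condition on $f$. In Theorem \ref{thm:euler} the noise is the only source of randomness, its variance $O(\sigma^2k_0^{-2\alpha})$ is as small as we like, and it vanishes on all modes $|k|<k_0$. Without it the result is false: if $f$ depends only on $x_2$, then $\theta_t=tf$ solves the inviscid equation. The constants depend on $q$ and $f$, and we say nothing about the limit $\sigma\to0$.
\end{remark}

\begin{remark}[The range of $\alpha$]
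The proof of Theorem \ref{thm:euler} works whenever $5\alpha^2+\alpha<3$, that is, up to $\alpha\approx0.68$. This restriction and the condition $4\alpha+\beta<2$ are needed only for the a priori bound of Section \ref{sec:rec}; elsewhere the scaling condition $\alpha+\beta/2<1$ of \cite{BG} could replace them. We do not know whether a stationary state exists for $\alpha$ close to $1$, nor whether the mixing is exponential.
\end{remark}

\begin{remark}[Comparison with previous works]
The closest results are \cite{GLP,LT,Row25}. On $\R^2$ and for finite times, \cite{GLP} proves well-posedness, anomalous regularization and integrability for Euler, SQG and porous media, and anomalous dissipation for Euler with $\alpha<1/2$. The paper \cite{LT} treats the unforced equations on $\T^2$ with the noise \eqref{eq:cutoff} and $\alpha<1/2$, and obtains exponential decay for small data. Stationary spectra are obtained in \cite{Row25} for the linear equation, up to logarithms. Theorem \ref{thm:turb} iii) is a stationary, nonlinear counterpart of the Yaglom-type law of \cite{DGP}. We do not regard the well-posedness statement of Section \ref{sec:wp} as new; we prove it because we need its constants.
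\end{remark}

\subsection{Main ideas of proof}

Following \cite{CM,GGM,BG}, we track weighted norms $\sum_n\varphi(n)|\hat g(n)|^2$, on whose weight the noise acts through a jump generator $L$. At high frequencies, $L$ acts on radial weights as a multiple of $-|n|^2(-\Delta)^\alpha$, where $\Delta$ is the Laplacian \emph{of $\R^4$}. Riesz potentials in $\R^4$ therefore give weights that are strictly dissipated at every frequency, and they also give the constant in Theorem \ref{thm:turb}. If the weight is flat up to a frequency $N$ which is a suitable power of $R$, then the dissipation absorbs every drift $\cK\theta$ with $\|\theta\|_p\le R$. The noise thus acts at least as a viscosity $\lambda=N^{-2\alpha}$, whatever the nonlinearity does.

The force needs a time of order $R$ to double a norm of size $R$. A stationary state should therefore exist if $\lambda^{-1}\ll R$, which is the condition $4\alpha+\beta<2$. For Euler we do better. The kinetic energy is conserved by the nonlinearity and dissipated by the noise, so large vorticity must concentrate on a small set, where a Nash-type inequality erodes it faster.

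For uniqueness we follow the scheme of \cite{HM06,HM08}, a gradient estimate combined with irreducibility. A perturbation $\xi$ of the solution is damped, except for the effect of the low modes of $\cK\xi$. If the noise contains these modes, we cancel them by a Girsanov shift, in the spirit of \cite{GL}. In general it does not, and the non-adapted controls of \cite{HM06} are not available, because our damping is a mean-square property of adapted processes. Instead we \emph{rotate} pairs of high-frequency Brownian motions by an adapted angle. This preserves the law of the noise and creates a drift along the Lie bracket of the two vector fields, which is a low mode. Adapted rotations go back to \cite{Bis,Dri}, and were used to couple L\'evy areas in \cite{BCK}. The new point is to make them work in infinite dimensions, uniformly in $\nu$.

\subsection{Structure of the paper}

Section \ref{sec:prel} contains the estimates for the noise and the nonlinearity, and Section \ref{sec:wp} constructs the inviscid dynamics. Recurrence and the gradient estimate are proved in Sections \ref{sec:rec} and \ref{sec:grad}. Section \ref{sec:erg} proves Theorems \ref{thm:euler} and \ref{thm:gsqg}, and Section \ref{sec:turb} proves Theorem \ref{thm:turb}. Four technical proofs are deferred to Appendix \ref{app}.

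\section{Preliminaries}\label{sec:prel}

\subsection{Notations and conventions}

Functions have zero mean unless stated otherwise. We set $\Z^2_0=\Z^2\setminus\{0\}$, $e_n=e^{in\cdot x}$, $\la y\ra=(1+|y|^2)^{1/2}$ and $\|g\|_{H^r}^2=\sum_{n\in\Z^2_0}|n|^{2r}|\hat g(n)|^2$. The projection on $|n|\le N$ is $\Pi_N$. We identify a Fourier multiplier with its symbol $\varphi$ and write $\|g\|_\varphi^2=\la\varphi g,g\ra$. We put $F=\|f\|_p$, which is finite as $H^1\subset L^p$, and $B_R=\{\|\theta\|_p\le R\}$. This ball is convex and compact in every $H^{-s}$, $s>0$.

Constants $C,c$ may depend on $\alpha,\beta,p,q,f$ and on auxiliary exponents, but not on $\nu,R,N,T$. \emph{When a radius $R\ge1$ is given, $K$ denotes any constant bounded by $CR^C$.} The letter $\cM$ denotes a continuous local martingale. Repeated noise indices are summed.

Let $b=\beta+2/p$. We take $p\ge4$ large and fix $\varrho\in(0,2-2\alpha-b)$ so that $\kappa:=2\alpha/\varrho$ satisfies
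\begin{equation}\label{eq:kappa}
\kappa(1+2\alpha)<3(1+\alpha)\ \text{ in Theorem \ref{thm:euler}},\qquad \kappa<1\ \text{ in Theorem \ref{thm:gsqg}}.
\end{equation}
This is possible because $5\alpha^2+\alpha<3$, respectively $4\alpha+\beta<2$. An exponent $s$ is \emph{admissible} if $0<s<2-\alpha-b$. We fix two of them. The first is $s_0=\min\{\alpha,1-\alpha\}$. The second, $s_1$, is chosen as follows.
\begin{itemize}
\item If $\alpha+\beta<1$, we take $p$ so large that $\alpha+b<1$, and choose $s_1>1$.
\item If $\alpha+\beta\ge1$, so that $q>0$ everywhere, we choose $s_1>\alpha$.
\end{itemize}
For $\chi:L^p\to\R$, $\osc\chi$ is its oscillation and $\Lip_R\chi$ is its Lipschitz constant on $B_R$ for the $H^{-s_1}$ norm. Since $s_1<2$, it suffices to estimate $\cW$ by testing against functions $\chi$ with values in $[0,1]$ and $\sup_R\Lip_R\chi\le1$.

\subsection{SPDE in It\^o form}

Write $\Z^2_0=\Z^2_+\cup(-\Z^2_+)$, where $\Z^2_+$ is a half-lattice containing $\{k_1>0\}$. Let $v_k=\sqrt{2q(k)}\,|k|^{-1}k^\perp\cos(k\cdot x)$ for $k\in\Z_+^2$, with sine in place of cosine for $k\in-\Z^2_+$. Then $W=v_kW^k$ with independent Brownian motions $W^k$. The operators $X_k=v_k\cdot\nabla$ are skew-adjoint, and $X_kX_k=c_0\Delta$ with $c_0=\frac12\sum_kq(k)$. As in \cite{BG}, we interpret \eqref{eq:spde} as
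\begin{equation}\label{eq:ito}
\dd\theta=\big[(\nu+\tfrac{c_0}2)\Delta\theta-u\cdot\nabla\theta+f\big]\dd t-X_k\theta\dd W^k .
\end{equation}

\begin{definition}\label{def:sol}
A solution is a progressively measurable process with weakly continuous paths in $L^p$ which satisfies \eqref{eq:ito} in the sense of distributions and, on bounded time intervals, belongs to $L^\infty_{\omega,t}L^p\cap L^2_{\omega,t}H^r$ for all $r<1-\alpha$. If $\nu>0$ we also require $\theta\in L^2_{\omega,t}H^1$.
\end{definition}

The viscous theory is standard; the proof is recalled in Appendix \ref{app}.

\begin{proposition}\label{prop:visc}
Let $\nu>0$.
\begin{enumerate}
\item[i)] Let $u$ be a given progressively measurable, divergence-free field, bounded in $L^4$. For every $g\in L^2$, not necessarily of zero mean, the linear equation \eqref{eq:ito} has a unique solution in $L^2_\omega(C_tL^2\cap L^2_tH^1)$. It has the form $S_tg+g^f_t$, where $S_t$ is the solution operator for $f=0$ and $\|g^f_t\|_p\le Ft$. The map $S_t$ preserves constants, means and positivity, and the $L^2$ and $L^p$ norms of $S_tg$ are a.s.\ nonincreasing.
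\item[ii)] For $\theta_0\in L^p$, the nonlinear equation \eqref{eq:ito} has a unique solution. It is a measurable function of $(\theta_0,W)$, and a.s., for $t'\le t$,
\begin{equation}\label{eq:apriori}
\|\theta_t\|_p\le\|\theta_{t'}\|_p+F(t-t'),\qquad \|\theta_t\|_2^2+2\nu\int_0^t\|\nabla\theta\|_2^2=\|\theta_0\|_2^2+2\int_0^t\la f,\theta\ra .
\end{equation}
\end{enumerate}
\end{proposition}

\subsection{Estimates for the noise covariance}

Let $\varphi$ be real and even, with $|\varphi(n)|\lesssim|n|^{-2s}$ and $s\in(0,2)$. Suppose that $g\in L^2_tH^{1-s}$ solves $\dd g=[(\nu+\frac{c_0}2)\Delta g+H]\dd t-X_kg\dd W^k$ with $H\in L^2_tH^{-1-s}$. It\^o's formula in the triple $H^{1-s}\subset H^{-s}\subset H^{-1-s}$ (see \cite{RL}) gives
\begin{equation}\label{eq:balance}
\dd\|g\|_\varphi^2=\big[\la(L\varphi)g,g\ra-2\nu\|\nabla g\|_\varphi^2+2\la\varphi g,H\ra\big]\dd t+\dd\cM,
\end{equation}
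where, as in \cite{GGM,Row25},
\[
L\varphi(n)=\sum_{k\in\Z^2_0}q(k)|P^\perp_kn|^2\big(\varphi(n+k)-\varphi(n)\big).
\]
The term $k=-n$ vanishes, because $P_k^\perp n=P_k^\perp(n+k)$.

Let $S^{-m}$ be the class of smooth radial functions with $|\partial^j\Phi(y)|\lesssim_j\la y\ra^{-m-|j|}$ for all $j$. We identify radial functions on $\R^2$ and on $\R^4$ with the same profile, and define
\begin{equation}\label{eq:riesz}
I\psi(x)=\frac{2\alpha^2(1-\alpha^2)}{\pi^3}\int_{\R^4}\frac{\psi(y)\dd y}{|x-y|^{4-2\alpha}},\quad\text{so that}\quad I\psi(0)=\frac{4\alpha^2(1-\alpha^2)}\pi\int_0^\infty\psi(r)r^{2\alpha-1}\dd r .
\end{equation}
Given $s$ and $N\ge2$, set
\[
\lambda=N^{-2\alpha},\qquad w(n)=\lambda|n|^2\la n/N\ra^{-2s-2\alpha},\qquad D(g)=\sum_nw(n)|\hat g(n)|^2 .
\]

\begin{lemma}\label{lem:lift}
Let $0<s<2-\alpha$, $\psi\in S^{-2s-2\alpha}$ and $\Phi=I\psi$. Then $\Phi\in S^{-2s}$, and $\varphi=\Phi(\cdot/N)$ satisfies
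\[
L\varphi(n)=-\sigma^2\lambda|n|^2\psi(n/N)+o(1)\,w(n)\qquad\text{as }N\to\infty,
\]
uniformly in $n\in\Z^2_0$. If $\psi=\la\cdot\ra^{-2s-2\alpha}$, then $\Phi\asymp\la\cdot\ra^{-2s}$.
\end{lemma}

The next lemma says that small-scale noise dissipates the kinetic energy. It is the only place where the special form \eqref{eq:cutoff} is used.

\begin{lemma}\label{lem:energy}
There is $k_*(\alpha)$ such that, if $q$ is given by \eqref{eq:cutoff} with $k_0\ge k_*$, then $L(|\cdot|^{-2})(n)\le-c|n|^{-2\alpha}$ for all $n\in\Z^2_0$.
\end{lemma}

Both lemmas are proved in Appendix \ref{app}.

\subsection{Functional estimates for the nonlinearity}

\begin{lemma}\label{lem:nonlin}
Let $s$ be admissible, $\Phi\in S^{-2s}$, $\varphi=\Phi(\cdot/N)$, $\theta\in L^p$ and $g\in L^2\cap H^{1-s}$. Then
\begin{align}
|\la\varphi g,\cK\theta\cdot\nabla g\ra|&\lesssim N^{-\varrho}\|\theta\|_pD(g),\label{eq:comm}\\
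|\la\varphi g,(I-\Pi_N)\cK g\cdot\nabla\theta\ra|&\lesssim N^{-\varrho}\|\theta\|_pD(g)\qquad\text{if }s\ge\alpha .\label{eq:stretch}
\end{align}
\end{lemma}

\begin{proof}
After an integration by parts, both left-hand sides are continuous in $g\in L^2\cap H^{1-s}$ by Sobolev embedding. So we may take $g$ to be a trigonometric polynomial, and $\|\theta\|_p=1$.

We start with \eqref{eq:comm}. Let $g_j$ and $u_j$, $j\ge0$, be the Littlewood--Paley blocks of $g$ and $u=\cK\theta$. By Bernstein's inequality \cite[Ch.~2]{BCD}, $\|u_j\|_\infty\lesssim2^{j(b-1)}$. Put $x_j=2^j/N$ and $a_j=2^j\la x_j\ra^{-s-\alpha}\|g_j\|_2$, so that $\sum_ja_j^2\asymp N^{2\alpha}D(g)$. The left-hand side of \eqref{eq:comm} is at most $\sum_{i\le j}|Q_{ij}|$, where
\[
Q_{ij}=\la\varphi g_j,u\cdot\nabla g_i\ra-\la g_j,u\cdot\nabla\varphi g_i\ra .
\]
This quantity does not change if a constant is subtracted from $\varphi$. When $x_j\le1$ we subtract $\Phi(0)$, and use $\nabla\Phi(0)=0$. On the annulus $|n|\asymp2^j$, the derivatives of order $l$ of the resulting symbol are $O(m_j2^{-jl})$, where $m_j=x_j^2$ if $x_j\le1$ and $m_j=x_j^{-2s}$ otherwise.

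If $j-3\le i\le j$, only the blocks $u_l$ with $l\le j+6$ contribute, and their sum has Lipschitz norm $O(2^{jb})$. We may localize the symbol to $|n|\asymp2^j$, and its kernel then has first moment $O(m_j2^{-j})$. Since $Q_{ij}$ is the matrix element of a commutator, $|Q_{ij}|\lesssim m_j2^{jb}\|g_i\|_2\|g_j\|_2$.

If $i\le j-4$, only the blocks with $|l-j|\le2$ contribute. Hence $|Q_{ij}|\lesssim m_{ij}2^{j(b-1)}2^i\|g_i\|_2\|g_j\|_2$, where $m_{ij}=x_j^2$ if $x_j\le1$ and $m_{ij}=\la x_i\ra^{-2s}$ otherwise.

In all cases we obtain
\[
|Q_{ij}|\lesssim N^{b-2}\min\{x_j^b,x_j^{-\delta}\}\,a_ia_j,\qquad\delta=2-b-\alpha-\max\{s,\alpha\}>0 .
\]
As $\sum_{i\le j}a_ia_j\le\sqrt{j+1}\sum_la_l^2$, the total is $O(N^{b-2+2\alpha}\sqrt{\log N})D(g)$. This gives \eqref{eq:comm}.

The left-hand side of \eqref{eq:stretch} is at most $\|\nabla\varphi g\|_2\|(I-\Pi_N)\cK g\|_{2p/(p-2)}$. Since $s\ge\alpha$,
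\begin{equation}\label{eq:gradphi}
\|\nabla\varphi g\|_2^2\lesssim N^{2\alpha}D(g).
\end{equation}
By Sobolev embedding and $s+\alpha<2-b$, the square of the second factor is bounded by a multiple of $\sum_{|n|>N}|n|^{2b-2}|\hat g(n)|^2\lesssim N^{2b-4+2\alpha}D(g)$.
\end{proof}

Lemmas \ref{lem:lift} and \ref{lem:nonlin} immediately give the following.

\begin{corollary}[Eddy viscosity]\label{cor:eddy}
Let $s$ be admissible and $R\ge1$. Set $N=C_sR^{1/\varrho}$ and $\varphi=(I\la\cdot\ra^{-2s-2\alpha})(\cdot/N)$, with $C_s$ large enough. Then $L\varphi\le-\frac{\sigma^2}2w$, and for $\theta\in B_R$ the left-hand sides of \eqref{eq:comm} and, if $s\ge\alpha$, of \eqref{eq:stretch} are at most $\frac{\sigma^2}{128}D(g)$.
\end{corollary}

We call these $N,\varphi,\lambda,w,D$ \emph{the objects associated with $(s,R)$}. They satisfy $\lambda\asymp R^{-\kappa}$ and $D(g)\gtrsim\lambda\|g\|^2_\varphi$. Up to factors $K$, the norms $\|g\|_\varphi$ and $D(g)^{1/2}$ are equivalent to $\|g\|_{H^{-s}}$ and $\|g\|_{H^{1-s-\alpha}}$. For any $N$,
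\begin{equation}\label{eq:wlower}
w(n)\ge\tfrac12\lambda\min\{|n|,N\}^2\qquad\text{if }s\le1-\alpha .
\end{equation}
Finally, let $\nu>0$ and let $g$ solve the linear equation \eqref{eq:ito} with $u=\cK\theta$, where $\theta_t\in B_R$. Then \eqref{eq:balance} gives
\begin{equation}\label{eq:eddy}
\dd\|g\|_\varphi^2\le\big[-cD(g)+2\la\varphi g,f\ra\big]\dd t+\dd\cM .
\end{equation}

\section{Strong existence via vanishing viscosity}\label{sec:wp}

\begin{theorem}\label{thm:wp}
For $\theta_0\in L^p$ and $\nu\in[0,1]$, equation \eqref{eq:ito} has a pathwise unique solution. It is adapted to $W$, it is Markov, and $\|\theta_t\|_p\le\|\theta_0\|_p+Ft$. If two solutions $\theta,\theta'$, with viscosities $\nu,\nu'$, take values in $B_R$ on $[0,T]$, then
\begin{gather}
\E\int_0^T\|\theta_t\|_{H^r}^2\dd t\le K(1+T)\qquad\text{for each }r<1-\alpha,\label{eq:reg}\\
\sup_{t\le T}\E\|\theta_t-\theta'_t\|_{H^{-s_1}}^2\le Ke^{KT}\big(\|\theta_0-\theta_0'\|_{H^{-s_1}}^2+|\nu-\nu'|\big).\label{eq:stab}
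\end{gather}
\end{theorem}

\begin{proof}
\textit{Step 1: Regularity.} For $\nu>0$, \eqref{eq:reg} follows by integrating \eqref{eq:eddy} with $g=\theta$ and an admissible $s\le1-\alpha-r$.

\textit{Step 2: Stability.} Let $\nu\ge\nu'\ge0$ and $\xi=\theta-\theta'$, and use the objects associated with $(s_1,R)$. Since $1-s_1<1-\alpha$, we can apply \eqref{eq:balance} to $\xi$, with viscosity $\nu'$ and
\[
H=-\cK\theta\cdot\nabla\xi-\cK\xi\cdot\nabla\theta'+(\nu-\nu')\Delta\theta .
\]
Corollary \ref{cor:eddy} absorbs the first term of $H$ and the high-frequency part of the second. By \eqref{eq:gradphi}, the remaining terms contribute at most $KD(\xi)^{1/2}(\|\xi\|_\varphi+(\nu-\nu')\|\nabla\theta\|_2)$. Hence
\[
\dd\|\xi\|^2_\varphi\le K\big[\|\xi\|_\varphi^2+(\nu-\nu')^2\|\nabla\theta\|_2^2\big]\dd t+\dd\cM ,
\]
where the term with $\nabla\theta$ is absent if $\nu=\nu'$. By \eqref{eq:apriori}, $(\nu-\nu')\int_0^T\|\nabla\theta\|_2^2\le K(1+T)$. Gr\"onwall's lemma gives \eqref{eq:stab}, and with it uniqueness.

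\textit{Step 3: Passage to the limit.} By \eqref{eq:stab}, the viscous solutions with datum $\theta_0$ are Cauchy in $C_tL^2_\omega H^{-s_1}$ as $\nu\to0$. By \eqref{eq:reg} and interpolation, they converge in $L^2_{\omega,t}L^2$. We can therefore pass to the limit in every term of \eqref{eq:ito}. The limit has a modification which is continuous in the sense of distributions, and it inherits the $L^p$ bound and \eqref{eq:reg} by lower semicontinuity. The Markov property follows from uniqueness and \eqref{eq:stab}.
\end{proof}

When $\alpha+\beta<1$ we have $s_1>1$, so Step 2 does not use the $H^r$ condition in Definition \ref{def:sol}. In particular, uniqueness for Euler holds in the whole class $L^\infty_{\omega,t}L^p$.

\section{Recurrence}\label{sec:rec}

\begin{proposition}\label{prop:rec}
There are $\delta,R_0>0$ such that, for $\nu\in(0,1]$ and $R\ge R_0$,
\begin{align}
\P\Big(\sup_{t\le T}\|\theta_t\|_p>2R\Big)&\le(1+T)e^{-R^\delta}&&\text{if }\theta_0\in B_R,\label{eq:exit}\\
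\P\big(\|\theta_t\|_p>R\big)&\le Ce^{-R^\delta}&&\text{if }t\ge\|\theta_0\|_p .\label{eq:tailbound}
\end{align}
Estimate \eqref{eq:tailbound} also holds for $\nu=0$.
\end{proposition}

\begin{proof}
Let $\delta>0$ be small, $R$ large and $T_1=2R^{1-\delta}$. The main claim is that
\begin{equation}\label{eq:trial}
\P(\|\theta_{T_1}\|_p\le R/2)\ge1/2\qquad\text{for all }\theta_0\in B_{3R}.
\end{equation}
Up to time $T_1$ the solution stays in $B_{4R}$. We use the objects associated with $(s_0,4R)$.

\textit{Step 1: Decay of the $L^2$ norm.} We first find a functional $0\le\mathcal H(\theta)\lesssim\|\theta\|_2^2$ such that
\begin{equation}\label{eq:H}
\frac{\dd}{\dd t}\E\mathcal H(\theta_t)\le-c\bar\lambda\,\E\|\theta_t\|_2^2+Q .
\end{equation}
In the setting of Theorem \ref{thm:gsqg}, take $\mathcal H=\|\theta\|_\varphi^2$. By \eqref{eq:eddy}, \eqref{eq:wlower} and Young's inequality, \eqref{eq:H} holds with $\bar\lambda=\lambda$ and $Q=C/\lambda$.

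In the setting of Theorem \ref{thm:euler}, take $\mathcal H=\|\theta\|^2_\varphi+\|\theta\|_{H^{-1}}^2$. Since $\la\Lambda^{-2}\theta,u\cdot\nabla\theta\ra=0$, Lemma \ref{lem:energy} and \eqref{eq:eddy} give
\[
\frac{\dd}{\dd t}\E\mathcal H\le\E\big[-cD(\theta)-c\|\theta\|^2_{H^{-\alpha}}+C\|f\|_{H^1}\|\theta\|_{H^{-1}}\big].
\]
By \eqref{eq:wlower}, distinguishing whether $|n|$ is below or above $\lambda^{-1/(2+2\alpha)}\le N$, we have $w(n)+|n|^{-2\alpha}\gtrsim\lambda^{\alpha/(1+\alpha)}$. So \eqref{eq:H} holds with $\bar\lambda=\lambda^{\alpha/(1+\alpha)}$ and $Q=C$.

In both cases, Gr\"onwall's lemma gives $\E\mathcal H(\theta_t)\lesssim Q/\bar\lambda$ at $t=C\bar\lambda^{-1}\log R$. Integrating \eqref{eq:H} over the next time interval of length $\bar\lambda^{-1}$, we find a deterministic $t_1\lesssim\bar\lambda^{-1}\log R$ with $\E\|\theta_{t_1}\|_2^2\lesssim Q/\bar\lambda$. The last quantity is of order $R^{2\kappa}$ in the first case and $R^{\kappa\alpha/(1+\alpha)}$ in the second. Put $M^2=\max\{1,R^{\kappa-1+2\delta}\}$, so that $M\le N$ and $\lambda M^2\gtrsim R^{2\delta-1}$. Note that the first condition in \eqref{eq:kappa} implies $\kappa\alpha/(1+\alpha)<1$. Hence \eqref{eq:kappa} gives, for $\delta$ small,
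\begin{equation}\label{eq:L2small}
t_1\le R^{1-\delta},\qquad M^2\,\E\|\theta_{t_1}\|^2_2=o(R^2)\quad\text{as }R\to\infty .
\end{equation}

\textit{Step 2: From $L^2$ to $L^p$.} We condition on time $t_1$. Let $S_t$ be the operator of Proposition \ref{prop:visc} for the drift $\cK\theta$, started at $t_1$. Let $g\ge0$ be in $L^2$, and let $g_t$ be $S_tg$ minus its mean. By positivity and conservation of the mean, $|\hat g_t(n)|\le\|g\|_1$. Splitting at frequency $M$ and using \eqref{eq:wlower}, we get the Nash-type inequality
\[
\|g_t\|_2^2\le CM^2\|g\|_1^2+2(\lambda M^2)^{-1}D(g_t).
\]
By \eqref{eq:eddy} with $f=0$,
\[
\frac{\dd}{\dd t}\E\|g_t\|_\varphi^2\le-c\lambda M^2\,\E\|g_t\|_2^2+C\lambda M^4\|g\|_1^2 .
\]
We apply Gr\"onwall's lemma and integrate over one more interval of length $(\lambda M^2)^{-1}$, as in Step 1. Since $\|S_tg\|_2$ is nonincreasing and $T_1-t_1\ge R^{1-\delta}$, this gives
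\[
\E\|S_{T_1}g\|_2^2\lesssim e^{-cR^\delta}\|g\|_2^2+M^2\|g\|_1^2 .
\]
Take $g=|\theta_{t_1}|^{p/2}$. By Jensen's inequality $|S_t\theta_{t_1}|^{p/2}\le S_tg$, and by Cauchy--Schwarz $\|g\|_1^2\le\|\theta_{t_1}\|_2^2\|\theta_{t_1}\|_p^{p-2}$. Removing the conditioning and using \eqref{eq:L2small}, we obtain $\E\|S_{T_1}\theta_{t_1}\|_p^p=o(R^p)$. Since $\|\theta_{T_1}\|_p\le\|S_{T_1}\theta_{t_1}\|_p+FT_1$, this proves \eqref{eq:trial}.

\textit{Step 3: Iteration.} Let $t_R=R/(4+4F)$ and $\theta_0\in B_{2R}$. On $[0,t_R]$ the solution stays in $B_{3R}$, and if it enters $B_{R/2}$ then it ends in $B_R$. This interval contains at least $cR^\delta$ consecutive intervals of length $T_1$. By \eqref{eq:trial} and the Markov property, after decreasing $\delta$,
\begin{equation}\label{eq:halving}
\P(\|\theta_{t_R}\|_p>R)\le e^{-R^\delta}\qquad\text{for }\theta_0\in B_{2R}.
\end{equation}
Applying this at the multiples of $t_R\ge1$ gives \eqref{eq:exit}. It also gives, for any $\theta_0$ and $t\ge t_R$,
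\[
\P(\|\theta_t\|_p>R)\le e^{-R^\delta}+\P(\|\theta_{t-t_R}\|_p>2R).
\]
Let $t\ge\|\theta_0\|_p$, so that the solution stays in $B_{(1+F)t}$ on $[0,t]$. We iterate the last inequality with the radii $2^jR$, until $2^jR\ge(1+F)t$. The total time used is at most $t/2$, and the final probability is zero. This proves \eqref{eq:tailbound}. The case $\nu=0$ follows from \eqref{eq:stab} and the lower semicontinuity of the norm.
\end{proof}

\section{Gradient estimates}\label{sec:grad}

In this section $\nu>0$, $s=s_1$ and $P_t=P^\nu_t$. Test functions $\chi$ are bounded, with $\Lip_R\chi<\infty$ for all $R$.

\subsection{Shifts and rotations of the noise}

Fix a solution $\theta$ on $[0,T]$ and a finite set $\mathcal I\subset\{k:q(k)>0\}$. Put $\Gamma_t=t+\int_0^t\|\nabla\theta\|_2^2$; by \eqref{eq:apriori} this process is bounded. A \emph{control} is a pair of progressively measurable processes $(A,h)$, where $A$ is an antisymmetric $\mathcal I\times\mathcal I$ matrix and $h\in\R^{\mathcal I}$, such that $\E\int_0^T(|A|^2+|h|^2)\dd\Gamma<\infty$. Given $\xi_0\in L^p$, consider the system
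\begin{equation}\label{eq:tangent}
\begin{split}
\dd z^k&=A_{kl}\dd W^l+h^k\dd t,\qquad z_0=0,\\
\dd\xi&=\big[(\nu+\tfrac{c_0}2)\Delta\xi-u\cdot\nabla\xi-\cK\xi\cdot\nabla\theta\big]\dd t-X_l\xi\dd W^l-X_k\theta\dd z^k .
\end{split}
\end{equation}

\begin{lemma}\label{lem:bismut}
System \eqref{eq:tangent} has a unique solution with $\xi\in L^2_\omega(C_tL^2\cap L^2_tH^1)$. The same holds if $(A,h)$ is prescribed as a linear function of $(\xi,z)\in L^2\times\R^{\mathcal I}$ with bounded, progressively measurable coefficients.

Suppose that $\theta_0$ and $\theta_0+\xi_0$ belong to $B_R$. Let $\tau\le T\le t$, where $\tau$ is a stopping time with finitely many values, and let $\ell$ be a constant with $\Lip_{R+FT}(P_{t-\tau}\chi)\le\ell$ a.s. Then
\[
\limsup_{\eps\downarrow0}\frac{|P_t\chi(\theta_0+\eps\xi_0)-P_t\chi(\theta_0)|}\eps\le\ell\,\E\|\xi_\tau\|_{H^{-s}}+C\osc\chi\ \E\Big(\int_0^\tau|h|^2\Big)^{1/2},
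\]
where $C$ is universal.
\end{lemma}

\begin{proof}
\textit{Step 1: The linear system.} In this proof, implicit constants may depend on $\nu,R,T,\mathcal I$. Let $v$ be divergence free and bounded in $L^4$. Let $X'_l=O_{kl}X_k$, where $O$ is an adapted orthogonal matrix acting on the indices in $\mathcal I$. Consider
\begin{equation}\label{eq:genlin}
\dd y=\big[(\nu+\tfrac{c_0}2)\Delta y-v\cdot\nabla y-\cK y\cdot\nabla\theta+H\big]\dd t-(X'_ly+G_l)\dd W^l .
\end{equation}
We have $\sum_l\|X'_ly\|_2^2=c_0\|\nabla y\|_2^2$ and $|\la y,\cK y\cdot\nabla\theta\ra|\lesssim\|\theta\|_4\|y\|_2^{1/2}\|\nabla y\|_2^{3/2}$. So \eqref{eq:genlin} is coercive, hence uniquely solvable \cite{RL}, and
\begin{equation}\label{eq:genenergy}
\dd\|y\|_2^2+\nu\|\nabla y\|_2^2\dd t\le C_\nu\Big(\|y\|_2^2+\|H\|^2_{H^{-1}}+\sum_l\|G_l\|_2^2\Big)\dd t+\dd\cM .
\end{equation}
This covers \eqref{eq:tangent}, whose free terms contribute $O(|A|^2+|h|^2)\dd\Gamma$. In the feedback case, \eqref{eq:genenergy} shows that the map from a control to the resulting feedback is a contraction for the norm $(\E\int_0^Te^{-m\Gamma}|\cdot|^2\dd\Gamma)^{1/2}$, if $m$ is large.

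\textit{Step 2: Change of noise.} By \eqref{eq:genenergy} and truncation, we may assume that $A,h$ are bounded and vanish after $\tau$. Let $W^\eps$ be obtained from $W$ by replacing the components in $\mathcal I$ with $\int_0^\cdot e^{\eps A}\dd W+\eps\int_0^\cdot h\dd t$. By the theorems of L\'evy and Girsanov, $W^\eps$ is a family of independent Brownian motions under $\rho^\eps\P$, where $\rho^\eps$ is the stochastic exponential of $-\eps\int(e^{-\eps A}h)\cdot\dd W$ at time $T$. Let $\theta^\eps$ be the solution driven by $W^\eps$ with datum $\theta_0+\eps\xi_0$. It stays in $B_{R+FT}$. By the Markov property, with $\bar\chi=P_{t-\tau}\chi$,
\[
P_t\chi(\theta_0+\eps\xi_0)-P_t\chi(\theta_0)=\E[\bar\chi(\theta^\eps_\tau)-\bar\chi(\theta_\tau)]+\E[(\rho^\eps-1)\bar\chi(\theta_\tau^\eps)].
\]
We may subtract a constant from $\chi$, so that $|\bar\chi|\le\osc\chi$. Since $(\rho^\eps-1)/\eps\to-\int_0^\tau h\cdot\dd W$ in $L^2_\omega$, the Burkholder--Davis--Gundy inequality gives the second term of the claim. It remains to show that $\xi^\eps=(\theta^\eps-\theta)/\eps$ satisfies $\xi^\eps_\tau\to\xi_\tau$ in $L^2_\omega L^2$.

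\textit{Step 3: Difference quotients.} The process $\xi^\eps$ solves \eqref{eq:genlin} with
\[
v=\cK\theta^\eps+\eps h^kv_k,\quad O=e^{\eps A},\quad H=-h^kX_k\theta,\quad G_l=\eps^{-1}(X_l'-X_l)\theta .
\]
It is therefore bounded in $L^2_{\omega,t}H^1$. Consequently $\|v-u\|_4$ is bounded and tends to $0$ in $L^2_{\omega,t}$. The difference $\xi^\eps-\xi$ solves \eqref{eq:genlin} with the same $v$ and $O$, zero initial datum, and
\[
\|H\|_{H^{-1}}\le\|v-u\|_4\|\xi\|_4,\qquad\sum_l\|G_l\|_2^2\lesssim\eps^2(\|\nabla\xi\|_2^2+\|\nabla\theta\|_2^2).
\]
We conclude by \eqref{eq:genenergy} and dominated convergence.
\end{proof}

\subsection{Brackets}

\begin{lemma}\label{lem:bracket}
Let $N\ge2$. There are a set $\mathcal I\subset\{k:q(k)>0,\ |k|\le CN\}$ and a linear map $v\mapsto\mathbf A(v)$, from mean-zero divergence-free fields with $\Pi_Nv=v$ to real antisymmetric matrices, such that $\mathbf A(v)_{kl}X_kX_l=v\cdot\nabla$ and $|\mathbf A(v)|\le CN^C\|v\|_2$.
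\end{lemma}

\begin{proof}
The operators $H_k=(\nabla^\perp e_k)\cdot\nabla$ satisfy $[H_k,H_l]=-(k^\perp\cdot l)H_{k+l}$. Fix an integer $m$ such that $q(k)\gtrsim|k|^{-2-2\alpha}$ for $|k|\ge m$. For $0<|n|\le N$, take $k=mn^\perp$ and $l=n-k$. Then $|k|,|l|\ge m$ and $[H_k,H_l]=m|n|^2H_n$. Each $H_k$ is a complex combination of $X_k$ and $X_{-k}$, with coefficients $O(|k|q(k)^{-1/2})$. It remains to expand $v\cdot\nabla$ in the $H_n$ and take real parts.
\end{proof}

For an operator $G$, let $\cL G=\frac{c_0}2(\Delta G+G\Delta)-X_lGX_l$. On multipliers this is $L$. The next lemma, proved in Appendix \ref{app}, says that $\cL$ raises the order by $2-2\alpha$ only.

\begin{lemma}\label{lem:order}
Let $-4<\gamma\le0$ and $j\in\Z^2$. Suppose that $Ge_n=m(n)e_{n+j}$, where $|\partial^lm(y)|\le\la y\ra^{\gamma-|l|}$ on $\R^2$ for $|l|\le2$. Then $(\cL G)e_n=\tilde m(n)e_{n+j}$, with $|\tilde m(n)|\lesssim\la j\ra^2|n|^{\gamma+2-2\alpha}$ for $n\ne0$.
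\end{lemma}

\subsection{The main estimate}

\begin{proposition}\label{prop:grad}
Let $1\le R'\le R$ and $0<T\le t$. For $\theta_0\in B_{R'}$, let $\tau=T\wedge\min\{j\in\mathbb N:\|\theta_j\|_p>R\}$. Suppose that, for all such $\theta_0$, we have $\P(\tau<T)\le\pi_0$ and $\Lip_{R+FT}(P_{t-\tau}\chi)\le\ell$ a.s. Then
\[
\Lip_{R'}(P_t\chi)\le C(R+T)^C\osc\chi+K\big(e^{-T/K}+\pi_0\big)^{1/4}\ell ,
\]
with constants independent of $\nu\in(0,1]$.
\end{proposition}

\begin{proof}
By \eqref{eq:stab}, $P_t\chi$ is continuous along segments of the convex set $B_{R'}$. By Lemma \ref{lem:bismut}, it suffices to find, for $\|\xi_0\|_{H^{-s}}\le1$, a control such that
\begin{equation}\label{eq:goal}
\E\Big(\int_0^\tau|h|^2\Big)^{1/2}\le C(R+T)^C,\qquad\E\|\xi_\tau\|_{H^{-s}}\le K\big(\E e^{-\tau/K}\big)^{1/4};
\end{equation}
the general case follows by linearity. On $[0,\tau]$ the solution stays in $B_{R+F}$. We work on this interval, with the objects associated with $(s,R+F)$.

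\textit{Step 1: The case $\alpha+\beta\ge1$.} Here $q>0$, so we can take $A=0$ and define $h$ by $h^kv_k=-\Pi_N\cK\xi$. Then $|h|^2\le K\|\xi\|_\varphi^2\le KD(\xi)$. The control cancels the low modes of $\cK\xi$ in \eqref{eq:tangent}, and Corollary \ref{cor:eddy} gives $\dd\|\xi\|_\varphi^2\le-cD(\xi)\dd t+\dd\cM$. Hence $\E\int_0^\tau|h|^2+\E[e^{\tau/K}\|\xi_\tau\|^2_\varphi]\le K$, and \eqref{eq:goal} follows by Cauchy--Schwarz.

From now on $\alpha+b<1<s$. We put $r=2-s-\alpha$, so that $\beta<r<1-\alpha$.

\textit{Step 2: The control.} Take $\mathcal I$ and $\mathbf A$ from Lemma \ref{lem:bracket}, and let $\gamma$ be a large number to be chosen. Define
\[
Z=z^kv_k,\qquad Y=Z\cdot\nabla,\qquad\eta=\xi+Y\theta,\qquad A=\mathbf A(-\Pi_N\cK\eta),\qquad h=-\gamma z .
\]
This feedback is allowed by Lemma \ref{lem:bismut}. The field $Z$ is a trigonometric polynomial of degree at most $K$. By It\^o's product rule,
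\[
\dd(Y\theta)=X_k\theta\dd z^k+Y\dd\theta-A_{kl}X_kX_l\theta\dd t .
\]
The first term cancels the last term of \eqref{eq:tangent}, and the third equals $\Pi_N\cK\eta\cdot\nabla\theta\dd t$. Therefore
\begin{align*}
\dd\eta&=\big[(\nu+\tfrac{c_0}2)(\Delta\xi+Y\Delta\theta)-u\cdot\nabla\eta-(I-\Pi_N)\cK\eta\cdot\nabla\theta+E\big]\dd t-(X_l\xi+YX_l\theta)\dd W^l,\\
E&=\nabla\cdot\Big(\theta\big(u\cdot\nabla Z-Z\cdot\nabla u+\cK Y\theta\big)+fZ\Big).
\end{align*}

\textit{Step 3: The balance for $\eta$.} Since $\xi,\theta\in L^2_tH^1$ and $s>1$, It\^o's formula applies to $\|\eta\|_\varphi^2$. We estimate four groups of terms.

The terms with $c_0$ and the quadratic variation add up to
\[
c_0\la\varphi\eta,\Delta\xi+Y\Delta\theta\ra+\sum_l\|X_l\xi+YX_l\theta\|_\varphi^2=\la\xi,(L\varphi)\xi\ra+2\la\xi,\cL(\varphi Y)\theta\ra-\la\theta,\cL(Y\varphi Y)\theta\ra .
\]
The operators $\varphi Y$ and $Y\varphi Y$ are sums of at most $K$ operators as in Lemma \ref{lem:order}, with $|j|\le K$. Their orders are $1-2s$ and $2-2s$, and their sizes are $K|z|$ and $K|z|^2$. So the last display is at most
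\[
-\tfrac{\sigma^2}2D(\xi)+K|z|D(\xi)^{1/2}\|\theta\|_{H^r}+K|z|^2\|\theta\|_{H^r}^2\le-\tfrac{\sigma^2}8D(\eta)+K|z|^2\|\theta\|^2_{H^r}.
\]
Here we used $D(\eta)\le2D(\xi)+2D(Y\theta)$ and $D(Y\theta)\le K|z|^2\|\theta\|^2_{H^r}$.

The viscous terms equal $-2\nu\|\nabla\eta\|^2_\varphi+2\nu\la\varphi\eta,[Y,\Delta]\theta\ra$. Since $[Y,\Delta]$ has order two, they are at most $K|z|^2\|\theta\|_{H^{1-s}}^2\le K|z|^2$.

By Corollary \ref{cor:eddy}, the two transport terms contribute at most $\frac{\sigma^2}{32}D(\eta)$.

Finally, $s\ge\alpha+2/p$ gives $\|\nabla\varphi\eta\|_{2p/(p-2)}\le KD(\eta)^{1/2}$. The vector field multiplying $\theta$ in $E$ has $L^2$ norm at most $K|z|\|\theta\|_{H^\beta}$. So $|\la\varphi\eta,E\ra|\le KD(\eta)^{1/2}|z|(1+\|\theta\|_{H^r})$.

Altogether, with $K$ independent of $\gamma$,
\[
\dd\|\eta\|_\varphi^2\le\big[-\tfrac{\sigma^2}{16}D(\eta)+K|z|^2(1+\|\theta\|_{H^r}^2)\big]\dd t+\dd\cM .
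\]

\textit{Step 4: Conclusion.} We have $\dd|z|^2=(-2\gamma|z|^2+|A|^2)\dd t+\dd\cM$ and $|A|^2+\|\eta\|_\varphi^2\le KD(\eta)$. So there is $\varsigma\in[1/K,1]$, independent of $\gamma$, such that $V=\|\eta\|^2_\varphi+\varsigma|z|^2$ satisfies
\[
\dd V\le\big[-\varsigma\|\eta\|^2_\varphi-2\varsigma\gamma|z|^2+K|z|^2(1+\|\theta\|^2_{H^r})\big]\dd t+\dd\cM .
\]
Fix $r'\in(r,1-\alpha)$ and let $G_t=\delta\int_0^t\|\theta\|^2_{H^{r'}}$. By \eqref{eq:reg} and the Markov property, we can choose $\delta^{-1}=C(R+T)^C$ so that $\E[G_T-G_t\mid\mathcal F_t]\le1/4$ for all $t\le T$. Khasminskii's lemma then gives $\E G_T^m\le m!\,4^{-m}$ for all $m$, hence $\E e^{2G_T}\le2$. By interpolation between $L^2$ and $H^{r'}$,
\[
K(1+\|\theta\|^2_{H^r})\le\varsigma\delta\|\theta\|^2_{H^{r'}}+K\delta^{-C}.
\]
Choosing $\gamma=C(R+T)^C$ large enough, we obtain
\[
\dd V\le\big[(\dot G-\varsigma)V-\varsigma\gamma|z|^2\big]\dd t+\dd\cM .
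\]
By localization and Fatou's lemma,
\[
\E\big[e^{\varsigma\tau-G_\tau}V_\tau\big]+\varsigma\gamma\,\E\int_0^\tau e^{-G}|z|^2\le V_0\le K .
\]
H\"older's inequality now gives $\E(\int_0^\tau|h|^2)^{1/2}\le K\sqrt\gamma$ and $\E V_\tau^{1/2}\le K(\E e^{-2\varsigma\tau})^{1/4}$. Since $s>1$, we have $\|\xi\|_{H^{-s}}\le\|\eta\|_{H^{-s}}+K|z|\|\theta\|_2\le KV^{1/2}$. This proves \eqref{eq:goal}.
\end{proof}

Together with recurrence, this gives an estimate for all times. For $m\ge0$, set $[\chi]_m=\sup_{R\ge1}R^{-m}\Lip_R\chi$.

\begin{corollary}\label{cor:LY}
For every $m\ge0$ there are $a,C,R_*>0$ such that, for $\nu\in(0,1]$ and $R\ge R_*$,
\begin{align}
\Lip_R(P_t\chi)&\le CR^C(\osc\chi+[\chi]_m)&&\text{for all }t\ge0,\label{eq:LY1}\\
\Lip_R(P_t\chi)&\le R^C\osc\chi+e^{-t^a}[\chi]_m&&\text{for }t\ge R^C.\label{eq:LY2}
\end{align}
\end{corollary}

\begin{proof}
We apply Proposition \ref{prop:grad} in two ways, always with initial data in $B_R$. First take $T=t$ and the exit level $R+Ft$. Then $\tau=t$, and
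\begin{equation}\label{eq:G1}
\Lip_R(P_t\chi)\le C(R+t)^C(\osc\chi+[\chi]_m).
\end{equation}
Next take the exit level $2R$, and let $T$ be a power of $R$ so large that $T/K\ge R$. By \eqref{eq:exit}, there are $d\ge2$ and $\delta'>0$ such that, for $R$ large and $t\ge R^d$,
\begin{equation}\label{eq:G2}
\Lip_R(P_t\chi)\le R^d\osc\chi+e^{-R^{\delta'}}\sup_{t-R^d\le t'\le t}\Lip_{R^d}(P_{t'}\chi).
\end{equation}
For $t<R^d$, \eqref{eq:LY1} follows from \eqref{eq:G1}. For $t\ge R^d$, put $R_j=R^{d^j}$ and let $J\ge1$ be the largest integer with $R_1+\dots+R_J\le t$. Then $t<2R_{J+1}$. We apply \eqref{eq:G2} $J$ times, and then \eqref{eq:G1} at radius $R_J$. As $P_t$ does not increase oscillations, we obtain
\[
\Lip_R(P_t\chi)\le\Big(R^d+\sum_{j=1}^{J-1}e^{-R_{j-1}^{\delta'}}R_{j+1}\Big)\osc\chi+Ce^{-R_{J-1}^{\delta'}}R_J^C\,(\osc\chi+[\chi]_m).
\]
For $R$ large, the sum is at most $1$. Since $R_{J-1}>(t/2)^{1/d^2}$, the last coefficient is at most $e^{-t^a}$ for some $a>0$. This gives both estimates.
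\end{proof}

\section{Unique ergodicity}\label{sec:erg}

We keep $s=s_1$. The last ingredient is that every solution visits a neighbourhood of $0$.

\begin{lemma}\label{lem:irr}
For $R\ge1$ and $\eps>0$ there are $t_0\in(0,1]$ and $p_0>0$ such that $\P(\|\theta_{t_0}\|_{H^{-s}}\le\eps)\ge2p_0$ for all $\theta_0\in B_R$ and $\nu\in(0,1]$.
\end{lemma}

\begin{proof}
Choose $M$ with $M^{-s}(R+F)\le\eps/2$. It suffices to make $\|\Pi_M\theta_{t_0}\|_2\le\eps/2$. Fix $k=(k_1,1)$ with $k_1>M$ and $q(k)>0$. As $k$ is primitive, $k^\perp\cdot n\ne0$ for $0<|n|\le M$. The flow of the shear $v_k$ is $x+av_k(x)$; let $e^a_n(x)=e_n(x+av_k(x))$. The scalar product of $e_n^a$ and $e_n^{a'}$ is
\[
\frac1{2\pi}\int_0^{2\pi}e^{ic_n(a-a')\cos y}\dd y\qquad\text{with }c_n\neq0,
\]
and it tends to $0$ as $|a-a'|\to\infty$. So for every $J$ there are $a_1,\dots,a_J$ such that $\sum_i|\la g,e_n^{a_i}\ra|^2\le2\|g\|_2^2$ for all $g\in L^2$ and $0<|n|\le M$. Fix $J$ large in terms of $M,R,\eps$. For every $\theta_0\in B_R$, one of these values, say $a$, satisfies $\sum_{0<|n|\le M}|\la\theta_0,e_n^a\ra|^2\le\eps^2/16$.

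Let $\mathbb Q$ be the measure under which $W^k$ has the additional drift $a/t_0$ on $[0,t_0]$. Test \eqref{eq:ito} with $e_n^{a(1-t/t_0)}$. The additional drift cancels the time derivative of the test function. All other terms are bounded using $\theta_t\in B_{R+F}$ and the $C^2$ norm of the test function, which is bounded independently of $t_0$. Hence
\[
\E_{\mathbb Q}|\la\theta_{t_0},e_n\ra-\la\theta_0,e_n^a\ra|^2\le C_{R,\eps}\,t_0 .
\]
For $t_0$ small, the desired event has $\mathbb Q$-probability at least $1/2$. By Cauchy--Schwarz, its $\P$-probability is at least $\frac14e^{-a^2/t_0}$.
\end{proof}

\begin{proof}[Proof of Theorems \ref{thm:euler} and \ref{thm:gsqg}]
Let $\chi$ take values in $[0,1]$ with $[\chi]_0\le1$, and put $\chi_t=P^\nu_t\chi$. The exponent $a>0$ may decrease from line to line.

\textit{Step 1: Choice of constants.} Let $\nu>0$. By \eqref{eq:LY1} there is $m$ with $\sup_t[\chi_t]_m\le C$. Fix $R_1$ so large that \eqref{eq:LY2} applies with this $m$ and $R=R_1$, and that the bound \eqref{eq:tailbound} at radius $R_1-F$ is at most $1/2$. Let $C_1$ be the coefficient of the oscillation in \eqref{eq:LY2}, and define
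\[
\mathcal U=\{\theta\in B_{R_1}:\|\theta\|_{H^{-s}}\le(4C_1)^{-1}\}.
\]
By \eqref{eq:tailbound} and Lemma \ref{lem:irr}, there are $t_0\le1$ and $p_0>0$ such that
\begin{equation}\label{eq:minor}
P^\nu_{\rho+t_0}(\theta_0,\mathcal U)\ge p_0\qquad\text{for all }\rho>0\text{ and }\theta_0\in B_\rho .
\end{equation}

\textit{Step 2: Decay of oscillations.} Fix $\rho$ large, and let $o(t)$ be the oscillation of $\chi_t$ on $B_\rho$. Let $\tilde\chi$ be $\chi_t$ truncated at its infimum and supremum over $B_\rho$. Then $\osc\tilde\chi=o(t)$, $[\tilde\chi]_m\le C$, and $\tilde\chi=\chi_t$ on $B_\rho$. By \eqref{eq:LY2}, the oscillation of $P_\rho^\nu\tilde\chi$ on $\mathcal U$ is at most $\frac12o(t)+Ce^{-\rho^a}$. By \eqref{eq:minor}, the oscillation of $P^\nu_{2\rho+t_0}\tilde\chi$ on $B_\rho$ is therefore at most
\[
(1-p_0)\,o(t)+p_0\big(\tfrac12o(t)+Ce^{-\rho^a}\big).
\]
By \eqref{eq:tailbound}, $|P^\nu_{2\rho+t_0}(\chi_t-\tilde\chi)|\le Ce^{-\rho^\delta}$ on $B_\rho$. Thus
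\[
o(t+2\rho+t_0)\le(1-p_0/2)\,o(t)+Ce^{-\rho^a}.
\]
We iterate, starting from $o\le1$, and choose $\rho=\sqrt t$. This gives
\begin{equation}\label{eq:osc}
|P^\nu_t\chi(\theta_0)-P^\nu_t\chi(\theta_0')|\le Ce^{-t^a}\qquad\text{for }\theta_0,\theta'_0\in B_{\sqrt t}.
\end{equation}
By \eqref{eq:stab}, both \eqref{eq:osc} and the bound $[\chi_t]_m\le C$ extend to $\nu=0$.

\textit{Step 3: The invariant measure.} Let $\nu\in[0,1]$. By \eqref{eq:tailbound}, the laws $P^\nu_t(0,\cdot)$ are concentrated on the compact sets $B_R$, uniformly in $t$. By \eqref{eq:stab}, $P^\nu_t\chi$ is continuous on each $B_R$. So the Krylov--Bogoliubov averages have a limit point $\mu^\nu$, and it is invariant. Letting $t\to\infty$ in \eqref{eq:tailbound} shows that every invariant probability measure $\mu$ on $L^p$ satisfies $\mu(\|\theta\|_p>R)\le Ce^{-R^\delta}$. Integrating \eqref{eq:osc} against $\mu(\mathrm d\theta_0')$ gives $|P_t^\nu\chi(\theta_0)-\int\chi\dd\mu|\le Ce^{-t^a}$ for $t\ge\|\theta_0\|_p^2$. This proves the mixing estimate and the uniqueness of $\mu$.
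\end{proof}

\section{The stationary state}\label{sec:turb}

\begin{proof}[Proof of Theorem \ref{thm:turb}]
\textit{Step 1: The inviscid limit.} Let $\chi$ be as in the previous proof, $\rho\ge1$, $\theta_0\in B_\rho$ and $t\le\rho$. All solutions involved stay in $B_{(1+F)\rho}$. Let $K\le C\rho^C$ be the constant of \eqref{eq:stab} for this ball. Divide $[0,t]$ into at most $C\rho^C$ steps of length $h\le1/K$, and write
\[
P^\nu_t\chi-P^0_t\chi=\sum_jP^\nu_{jh}(P^\nu_h-P^0_h)P^0_{t-(j+1)h}\chi .
\]
By \eqref{eq:stab} and $[P^0_{t'}\chi]_m\le C$, the sum is at most $C\rho^C\sqrt\nu$ at $\theta_0$. For $t\ge\rho\ge\|\theta_0\|_p^2$, both laws are within $Ce^{-\rho^a}$ of their invariant measures. Hence both distances in i) are at most $C\rho^C\sqrt\nu+Ce^{-\rho^a}$. Choosing $\rho=R^2+|\log\nu|^{1/a}$ proves i).

\textit{Step 2: The flux identity.} Let $\nu>0$. From now on $\E$ denotes the average with respect to $\mu^\nu$, and $a_n=\E|\hat\theta(n)|^2$. By \eqref{eq:apriori} and stationarity,
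\[
\epsilon_\nu:=\nu\E\|\nabla\theta\|_2^2=\E\la f,\theta\ra .
\]
By i) and the tail bounds, $\epsilon_\nu\to\epsilon$ as $\nu\to0$.

Take $s=s_0$. Now $N$ is a free parameter, and we write $D_N$ for $D$. Stationarity, \eqref{eq:reg} with $T=1$ and the tail bound give
\begin{equation}\label{eq:moments}
\sup_{\nu}\E\big[(1+\|\theta\|_p)^m\|\theta\|^2_{H^{1-\alpha-s}}\big]<\infty\qquad\text{for every }m .
\end{equation}
Let $\psi\in S^{-2s-2\alpha}$, $\Phi=I\psi$ and $\varphi=\Phi(\cdot/N)$. Averaging \eqref{eq:balance} gives
\[
-\sum_nL\varphi(n)a_n+2\nu\sum_n|n|^2\varphi(n)a_n=2\Phi(0)\epsilon_\nu+2\E\la(\varphi-\Phi(0))\theta,f\ra-2\E\la\varphi\theta,u\cdot\nabla\theta\ra .
\]
For the last term we use \eqref{eq:comm}, and distinguish whether $\|\theta\|_p\le N^{\varrho/2}$ or not. On the second event we use $D_N(\theta)\le N^{2s}\|\theta\|^2_{H^{1-\alpha-s}}$ and \eqref{eq:moments}. The term is therefore $O(N^{-\varrho/2})\E D_N(\theta)+O(N^{-2})$.

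For the term with $f$, note that $|\varphi(n)-\Phi(0)|\lesssim\min\{|n|/N,1\}^2$. By \eqref{eq:wlower} and Cauchy--Schwarz,
\[
|\la(\varphi-\Phi(0))\theta,f\ra|\lesssim N^{\alpha-2}D_N(\theta)^{1/2}\|f\|_{H^1}\lesssim N^{\alpha-1}D_N(\theta)+N^{\alpha-3}.
\]
With Lemma \ref{lem:lift}, we conclude that as $N\to\infty$, uniformly in $\nu\in(0,1]$,
\begin{equation}\label{eq:flux}
\sigma^2N^{-2\alpha}\sum_n|n|^2\psi(n/N)a_n+2\nu\sum_n|n|^2\varphi(n)a_n=2\Phi(0)\epsilon_\nu+o(1)\E D_N(\theta)+o(N^{-2\alpha}).
\end{equation}

\textit{Step 3: The zeroth law.} Take $\psi=\la\cdot\ra^{-2s-2\alpha}$. The first term of \eqref{eq:flux} is then $\sigma^2\E D_N(\theta)$, and the second is nonnegative. So for $N$ large,
\begin{equation}\label{eq:Dbound}
\E D_N(\theta)\le C\epsilon_\nu+o(N^{-2\alpha}).
\end{equation}
Testing the stationary equation with a smooth $g$ such that $\la f,g\ra=1$ gives $1\lesssim\E\|\theta\|_2^2+\E\|\theta\|_2$. By \eqref{eq:wlower}, $\E D_N(\theta)\ge cN^{-2\alpha}$ uniformly in $\nu$. Fixing $N$ large in \eqref{eq:Dbound} shows that $\inf_\nu\epsilon_\nu>0$. This proves ii).

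\textit{Step 4: The spectrum.} By \eqref{eq:Dbound} and \eqref{eq:wlower}, for $N$ large and all $\nu\in(0,1]$,
\begin{equation}\label{eq:upper}
\E D_N(\theta)\le C,\qquad\sum_{|n|>N}a_n\le CN^{2\alpha-2}.
\end{equation}
Let $\psi$ be smooth, radial and compactly supported away from $0$. Then $|\Phi|\lesssim\la\cdot\ra^{2\alpha-4}\le\la\cdot\ra^{-2s-2\alpha}$, so the viscous term in \eqref{eq:flux} is $O(\nu N^{2\alpha})$. By \eqref{eq:flux} and \eqref{eq:riesz}, as $N\to\infty$ and $\nu N^{2\alpha}\to0$,
\[
N^{-2\alpha}\sum_n|n|^2a_n\,\delta_{|n|/N}\longrightarrow\frac{8\alpha^2(1-\alpha^2)}\pi\,\frac{\epsilon}{\sigma^2}\,r^{2\alpha-1}\dd r\qquad\text{vaguely on }(0,\infty).
\]
We integrate $r^{-2}\mathbf 1_{r>1}$ against these measures. This is allowed because, by \eqref{eq:upper}, the region $r>M$ contributes $O(M^{2\alpha-2})$. We obtain iii) for $\nu>0$. Finally, for fixed $N$, the sum $\sum_{|n|>N}a_n$ converges as $\nu\to0$ to the corresponding sum for $\mu^0$, by i), the tail bounds and \eqref{eq:upper}. A diagonal argument gives the case $\nu=0$.
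\end{proof}

\appendix
\section{Technical lemmas}\label{app}

\begin{proof}[Proof of Proposition \ref{prop:visc}]
For i), the operator $u\cdot\nabla$ is skew-symmetric and bounded from $H^1$ to $H^{-1}$, and $\sum_k\|X_kg\|_2^2=c_0\|\nabla g\|_2^2$. The equation is thus linear and coercive in the triple $H^1\subset L^2\subset H^{-1}$, so it has a unique variational solution $g_t$, see \cite{RL}. Let $\Psi\in C^2(\R)$ be convex with bounded second derivative. In It\^o's formula for $\int\Psi(g_t)$ (see \cite{Kry}), the transport and stochastic terms vanish because the fields are divergence free, and the terms with $c_0$ cancel. Hence
\[
\dd\int\Psi(g_t)=\int\big(-\nu\Psi''(g_t)|\nabla g_t|^2+\Psi'(g_t)f\big)\dd t .
\]
Taking $\Psi(x)=x^2$ gives the energy identity. Taking $\Psi$ positive exactly on $(-\infty,0)$ gives positivity. Approximating $|x|^p$ from below gives the $L^p$ bounds.

For ii), let $\theta^{i+1}$ solve the linear equation with drift $\cK\theta^i$ and datum $\theta_0$. All iterates obey the same deterministic $L^p$ bound. The differences $\zeta^i=\theta^{i+1}-\theta^i$ satisfy, pathwise,
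\[
\frac{\dd}{\dd t}\|\zeta^i\|_2^2+\nu\|\nabla\zeta^i\|_2^2\le\nu^{-1}\|\theta^i\|^2_4\|\cK\zeta^{i-1}\|^2_4\lesssim_{\nu,\theta_0,T}\|\zeta^{i-1}\|_2\|\nabla\zeta^{i-1}\|_2 .
\]
So the iteration contracts in $C_tL^2\cap L^2_tH^1$ on time intervals of a fixed deterministic length. The same estimate gives uniqueness.
\end{proof}

\begin{proof}[Proof of Lemma \ref{lem:lift}]
\textit{Step 1: Symbol bounds.} For $|x|\le2$, move the derivatives in \eqref{eq:riesz} onto $\psi$. For $|x|\ge2$, split $\psi$ with a smooth cutoff at scale $|x|/4$. The inner part is supported in $|y|\le|x|/2$ and has $L^1(\R^4)$ norm $O(|x|^{4-2s-2\alpha})$; for this part we differentiate the kernel. The derivatives of order $j$ of the outer part are $O((|x|+|y|)^{-2s-2\alpha-j})$, and we integrate them against the kernel. Both parts give $O(|x|^{-2s-j})$, so $\Phi\in S^{-2s}$. For $\psi=\la\cdot\ra^{-2s-2\alpha}$, the lower bound follows by integrating over $|y-x|\le\la x\ra$.

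\textit{Step 2: The continuum identity.} We claim that
\begin{equation}\label{eq:lift}
\mathrm{p.v.}\int_{\R^2}\frac{|P_y^\perp x|^2}{|y|^{2+2\alpha}}\big(\Phi(x+y)-\Phi(x)\big)\dd y=-|x|^2\psi(x).
\end{equation}
We may take $x=(|x|,0)$, so that $|P_y^\perp x|^2=|x|^2y_2^2/|y|^2$. For any function $G$ we have $\int_\R y_2^2G(|y_2|)\dd y_2=\frac1{2\pi}\int_{\R^3}G(|y'|)\dd y'$. Since $\Phi$ is radial, the left-hand side of \eqref{eq:lift} equals
\[
\frac{|x|^2}{2\pi}\,\mathrm{p.v.}\int_{\R^4}\frac{\Phi(x+y)-\Phi(x)}{|y|^{4+2\alpha}}\dd y=-\frac{|x|^2}{2\pi c_\alpha}(-\Delta_{\R^4})^\alpha\Phi(x),\qquad c_\alpha=\frac{4^\alpha\Gamma(2+\alpha)}{\pi^2|\Gamma(-\alpha)|}.
\]
The inverse of $(-\Delta_{\R^4})^\alpha$ has kernel $c'_\alpha|y|^{2\alpha-4}$, with $c'_\alpha=\Gamma(2-\alpha)/(4^\alpha\pi^2\Gamma(\alpha))$, see \cite{Lan}. As $2\pi c_\alpha c'_\alpha=2\alpha^2(1-\alpha^2)/\pi^3$, we have $I=2\pi c_\alpha(-\Delta_{\R^4})^{-\alpha}$. This proves \eqref{eq:lift}.

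\textit{Step 3: Riemann sums.} Let $\rho=\la n/N\ra$, $M=N\rho$, $\zeta=n/M$ and $\Phi_\rho=\rho^{2s}\Phi(\rho\,\cdot)$. Then $\rho^{-2}+|\zeta|^2=1$ and $|\partial^j\Phi_\rho(y)|\lesssim(\rho^{-2}+|y|^2)^{-s-|j|/2}$. Symmetrizing in $k=My$ gives
\[
\frac{L\varphi(n)}{w(n)}=\frac1{M^2}\sum_{y\in M^{-1}\Z^2_0}M^{2+2\alpha}q(My)\,\frac{|P_y^\perp\zeta|^2}{|\zeta|^2}\Big(\frac{\Phi_\rho(\zeta+y)+\Phi_\rho(\zeta-y)}2-\Phi_\rho(\zeta)\Big).
\]
By \eqref{eq:tail}, $M^{2+2\alpha}q(My)\lesssim|y|^{-2-2\alpha}$, and this factor converges to $\sigma^2|y|^{-2-2\alpha}$ uniformly away from $0$. For $|y|\le1/4$ the bracket is $O(|y|^2)$, so the summand is $O(|y|^{-2\alpha})$. For $|y|>1/4$ the summand is
\[
O\Big(|y|^{-2-2\alpha}\Big(1+\sum_\pm|\zeta\pm y|^{2-2s}\mathbf 1_{|\zeta\pm y|\le1}\Big)\Big).
\]
Indeed, $\Phi_\rho$ is bounded if $|\zeta|\le1/2$, and otherwise we use $|P^\perp_y\zeta|\le|\zeta\pm y|$. The points $\pm\zeta$ belong to the lattice and contribute zero. Since $\alpha<1$ and $s<2$, small neighbourhoods of $0$, $\pm\zeta$ and $\infty$ contribute little to both the sum and the corresponding integral, uniformly in $n$. Outside them, the limiting integrand is uniformly Lipschitz. As the mesh is at most $1/N$, the sum differs from the integral by $o(1)$, uniformly in $n$. By scaling and \eqref{eq:lift}, the integral equals $-\sigma^2\lambda|n|^2\psi(n/N)/w(n)$.
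\end{proof}

\begin{proof}[Proof of Lemma \ref{lem:energy}]
Let $G(n,k)$ be the even part in $k$ of $|P_k^\perp n|^2(|n+k|^{-2}-|n|^{-2})$, the latter being set to $0$ at $k=-n$. Then $G$ is homogeneous of degree zero, $|G|\le1$, and $|G|\lesssim|k|^2/|n|^2$. With $M=\max\{|n|,k_0\}$, the quantity $\sigma^{-2}M^{2\alpha}L(|\cdot|^{-2})(n)$ is the Riemann sum of mesh $1/M$ for
\[
J=\int_{|y|\ge k_0/M}|y|^{-2-2\alpha}G(n/M,y)\dd y .
\]
Either $k_0/M=1$ or $|n|/M=1$, so the integrand is $O(\min\{|y|^{-2\alpha},|y|^{-2-2\alpha}\})$. It is uniformly Lipschitz away from $0$, $\pm n/M$ and the circle $|y|=k_0/M$. So the sum differs from $J$ by $o(1)$ as $k_0\to\infty$, uniformly in $n$. The Poisson kernel identity
\[
\frac1{2\pi}\int_0^{2\pi}\frac{\sin^2t\dd t}{1+a^2+2a\cos t}=\frac12\min\{1,a^{-2}\}
\]
shows that the mean of $G(n,\cdot)$ on the circle of radius $r$ is $-\frac12(1-|n|^2/r^2)_+$. Hence $J\le-\pi\int_1^\infty r^{-1-2\alpha}(1-r^{-2})\dd r<0$. The claim follows since $M\le k_0|n|$.
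\end{proof}

\begin{proof}[Proof of Lemma \ref{lem:order}]
Using $\sum_kq(k)P_k^\perp=c_0I$, a direct computation gives
\[
\tilde m(n)=\sum_kq(k)\big(P_k^\perp n\cdot P_k^\perp(n+j)\big)\big(m(n+k)-m(n)\big)-\frac{c_0}2|j|^2m(n).
\]
The coefficient $P_k^\perp n\cdot P_k^\perp(n+j)$ is even in $k$, and it is bounded by a multiple of $\la j\ra\min\{|n|,|n+k|\}^2$. For $|k|\le|n|/2$ we symmetrize, and obtain
\[
\la j\ra|n|^{\gamma}\sum_{|k|\le|n|}q(k)|k|^2\lesssim\la j\ra|n|^{\gamma+2-2\alpha}.
\]
For $|k|>|n|/2$ we have $\sum q(k)\lesssim|n|^{-2\alpha}$. This gives the same bound for the terms with $m(n)$, and for those with $m(n+k)$ and $|n+k|>|n|/2$. The remaining terms contribute at most a multiple of $\la j\ra|n|^{-2-2\alpha}\sum_{0<|l|\le|n|}|l|^{2+\gamma}$. This is again of the required size, because $\gamma>-4$.
\end{proof}

\end{document}
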